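\documentclass[11pt,a4paper]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\e}{\varepsilon}
\newcommand{\abs}[1]{\left\lvert #1 \right\rvert}
\newcommand{\sumstar}{\sideset{}{^*}\sum}

\title[Kloosterman sums and Kuznetsov's bound]{Moments of Kloosterman sums and Kuznetsov's bound in the Linnik--Selberg problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The Linnik--Selberg problem concerns the size of the sum of $S(m,n;c)/c$ over $c\leq x$, where $S(m,n;c)$ is the Kloosterman sum. We show that Kuznetsov's estimate $O(x^{1/6}(\log x)^{1/3})$ can be replaced by $O(x^{1/6}(\log x)^{-1/20})$. We also determine the order of magnitude of every positive moment of $\abs{S(m,n;c)}$ as the modulus varies, even in short intervals. This closes the gap between the upper and lower bounds of Fouvry and Michel. The proofs rest on Katz's equidistribution theorem and on a Brun--Titchmarsh inequality for twisted multiplicative functions.
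\end{abstract}
\maketitle

\section{Introduction}
Fix non-zero integers $m$ and $n$, write $e(t)=e^{2\pi it}$, and let
\begin{equation*}
S(m,n;c)=\sum_{\substack{a \bmod c\\ a\bar a\equiv 1 \bmod c}}e\left(\frac{ma+n\bar a}{c}\right)
\end{equation*}
be the Kloosterman sum. Linnik \cite{Linnik} and Selberg \cite{Selberg} conjectured that
\begin{equation}\label{LS}
\sum_{c\leq x}\frac{S(m,n;c)}{c}
\end{equation}
is $O(x^{\e})$ as $x\to\infty$. Weil's bound
\begin{equation}\label{weil}
\abs{S(m,n;c)}\leq \tau(c)(m,n,c)^{1/2}c^{1/2},
\end{equation}
see \cite[Cor.~11.12]{IK}, gives $O(x^{1/2}\log x)$. In 1980 Kuznetsov \cite{Kuznetsov} used his trace formula to show, for $m,n>0$, that
\begin{equation}\label{kuznetsov-bound}
\sum_{c\leq x}\frac{S(m,n;c)}{c}=O\big(x^{1/6}(\log x)^{1/3}\big).
\end{equation}
Estimates with the exponent $1/6+\e$ have since been obtained in greater generality by Goldfeld and Sarnak \cite{GS}, with explicit dependence on $m$ and $n$ by Sarnak and Tsimerman \cite{ST}, and for $mn<0$ by K{\i}ral \cite{Kiral}. To our knowledge the dependence on $x$ in \eqref{kuznetsov-bound} has remained the best available, and it was not known whether \eqref{LS} is $O(x^{1/6})$. We prove that it is $o(x^{1/6})$.

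\begin{theorem}\label{main} Let $m$ and $n$ be non-zero integers. For $x\geq 2$ we have
\begin{equation*}
\sum_{c\leq x}\frac{S(m,n;c)}{c}=O_{m,n}\left(\frac{x^{1/6}}{(\log x)^{\kappa}}\right),\qquad \kappa=\frac13-\frac{8}{9\pi}=0.0503\ldots
\end{equation*}
\end{theorem}

\begin{remark}
The gain over \eqref{kuznetsov-bound} is a power of $\log x$. We do not lower the exponent $1/6$, and the conjecture of Linnik and Selberg remains open. Logarithmic savings at comparable barriers were found by Rankin \cite{Rankin} for sums of Hecke eigenvalues, and by Chatzakos, Cherubini, Lester and Risager \cite{CCLR} for the hyperbolic circle problem at Heegner points. Like Rankin, we gain by averaging absolute values over a short interval.
\end{remark}

The interval in question has length about $x^{2/3}$ and appears when a smooth cut-off is replaced by a sharp one. Let
\begin{equation*}
d\mu(t)=\frac{1}{2\pi}\sqrt{4-t^2}\,dt
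\end{equation*}
be the Sato--Tate measure on $[-2,2]$, and for $\nu>0$ let
\begin{equation*}
M(\nu)=\int_{-2}^2\abs{t}^\nu d\mu(t)=\frac{2^\nu\,\Gamma((\nu+1)/2)}{\sqrt{\pi}\,\Gamma(\nu/2+2)}.
\end{equation*}
For instance $M(1)=8/(3\pi)$, $M(2)=1$, and $M(4)=2$. We deduce Theorem \ref{main} from the case $\nu=1$ of the following result.

\begin{theorem}\label{moments} Let $m$ and $n$ be non-zero integers, let $\nu,\e>0$, and let $x$ be sufficiently large.
\begin{enumerate}[label=(\roman*)]
\item\label{upper} If $x^{\e}\leq y\leq x$, then
\begin{equation*}
\sum_{x<c\leq x+y}\abs{\frac{S(m,n;c)}{\sqrt c}}^{\nu}\ll y(\log x)^{M(\nu)-1}.
\end{equation*}
\item\label{lower} If $x^{3/5+\e}\leq y\leq x$, then
\begin{equation*}
\sum_{x<c\leq x+y}\abs{\frac{S(m,n;c)}{\sqrt c}}^{\nu}\gg y(\log x)^{M(\nu)-1}.
\end{equation*}
\end{enumerate}
The implied constants depend only on $m$, $n$, $\nu$, and $\e$.
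\end{theorem}

\begin{remark}
Summing over dyadic intervals we obtain the exact order of magnitude of all moments. In particular
\begin{equation}\label{long}
\sum_{c\leq x}\frac{\abs{S(m,n;c)}}{\sqrt c}\asymp \frac{x}{(\log x)^{1-8/(3\pi)}},\qquad \sum_{c\leq x}\frac{S(m,n;c)^2}{c}\asymp x.
\end{equation}
The closest earlier work is that of Fouvry and Michel \cite{FM}. For the first sum in \eqref{long}, with $m=n=1$, they proved the upper bound with an extra power of $\log\log x$, and a lower bound of the shape $x(\log x)^{-1+o(1)}$. Kowalski and Soundararajan \cite{KS} have upper bounds of the same type for more general exponential sums. Both papers concern long intervals.
\end{remark}

\begin{remark}
As $3/5<2/3$, the sum of absolute values that occurs in the proof of Theorem \ref{main} is estimated without loss. Any further gain from that interval has to come from the signs of the Kloosterman sums.
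\end{remark}

Kloosterman sums are not multiplicative in $c$, and their distribution over prime moduli is unknown. However, if $c=qr$ with $(q,r)=1$, then the factor of $S(m,n;c)$ belonging to $q$ depends only on the class of $r$ modulo $q$, and can be averaged over $r$. This idea is due to Hooley \cite{Hooley}, and Fouvry and Michel combined it with Katz's vertical Sato--Tate law \cite{Katz}. For Theorem \ref{moments}\ref{upper} we insert it in the factorization argument of Erd\H{o}s \cite{Erdos} and Shiu \cite{Shiu}.

For Theorem \ref{moments}\ref{lower} we must also keep the factor belonging to $r$ away from zero. Here we use an observation of Michel \cite{Michel}: a product of boundedly many terms is rarely small if each term is rarely small, whatever their joint distribution. We carry this out inside every reduced residue class modulo $q$, for all $q$ up to a small power of $x$, see Proposition \ref{large-values}. It is this uniformity that produces the correct power of $\log x$.

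Throughout, $p$ and $\ell$ denote primes, and a star restricts a sum to reduced residue classes. Implied constants may depend on $m$, $n$, $\nu$, and $\e$.

\section{Equidistribution of Kloosterman sums}\label{sec-equi}
For $(a,c)=1$ we put
\begin{equation*}
K(a;c)=c^{-1/2}S(m\bar a,n\bar a;c).
\end{equation*}
This real number depends only on $a$ modulo $c$, and \eqref{weil} gives $K(a;c)\ll\tau(c)$. If $p\nmid mn$, then $\abs{K(a;p)}\leq 2$. By the Chinese remainder theorem
\begin{equation}\label{twisted}
K(a;qr)=K(ar;q)K(aq;r),\qquad (q,r)=1.
\end{equation}
Let $U_k$ be the polynomial defined by $U_k(2\cos\theta)=\sin((k+1)\theta)/\sin\theta$. The $U_k$, $k\geq 0$, are orthonormal with respect to $\mu$. We need Katz's theorem in the following form, cf.\ \cite{Michel}.

\begin{theorem}[Katz]\label{katz} Let $p\nmid 2mn$. For all integers $k\geq1$ and $h$ we have
\begin{equation*}
\Big\lvert\,\sumstar_{a\bmod p}U_k(K(a;p))\,e(ha/p)\Big\rvert\leq 2(k+1)\sqrt p.
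\end{equation*}
\end{theorem}

Let us recall how this follows from \cite[Thms.~4.1.1 and 11.1]{Katz}. The normalized Kloosterman sheaf on $\mathbb G_m/\mathbb F_p$ is lisse of rank two and pure of weight zero, with trivial determinant and trace function $b\mapsto -p^{-1/2}S(1,b;p)$. It is tame at $0$, its breaks at $\infty$ equal $1/2$, and its geometric monodromy group is $\mathrm{SL}_2$. Since $\mathrm{SL}_2$ is connected, the pull-back under $a\mapsto mn/a^2$ has the same monodromy group. Take the $k$-th symmetric power of this pull-back and twist it by the Artin--Schreier sheaf of $e(ha/p)$. The result is geometrically irreducible of rank $k+1\geq2$, and all its breaks at $0$ and $\infty$ are at most $1$. Hence only its $H^1_c$ can be non-zero, and by the Euler--Poincar\'e formula this has dimension at most $2(k+1)$. Deligne's theorem \cite{Deligne} now gives the bound.

We draw two consequences. The first concerns the averages
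\begin{equation*}
g_\nu(q)=\frac{1}{\varphi(q)}\,\sumstar_{a\bmod q}\abs{K(a;q)}^\nu,
\end{equation*}
which are multiplicative in $q$ by \eqref{twisted}.

\begin{lem}\label{mean-values} For large $z$ we have
\begin{equation*}
\sum_{p\leq z}\frac{g_\nu(p)}{p}=M(\nu)\log\log z+O(1),\qquad \sum_{q<z}\frac{g_\nu(q)}{q}\gg(\log z)^{M(\nu)}.
\end{equation*}
\end{lem}
\begin{proof}
Let $\gamma=\min(\nu,1)$. By Jackson's theorem there is, for each $D\geq1$, a polynomial $\sum_{k\leq D}b_kU_k(t)$ that differs from $\abs t^\nu$ by $O(D^{-\gamma})$ on $[-2,2]$. Orthonormality gives $b_k\ll1$ and $b_0=M(\nu)+O(D^{-\gamma})$. Theorem \ref{katz} with $h=0$ and $D=\lceil p^{1/6}\rceil$ yields
\begin{equation*}
g_\nu(p)=M(\nu)+O(D^{-\gamma}+D^2p^{-1/2})=M(\nu)+O(p^{-\gamma/6}).
\end{equation*}
The finitely many primes dividing $2mn$ are absorbed in the error term. The first claim follows from Mertens' theorem.

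For the second claim, give the weight $g_\nu(q)/q$ to each squarefree $q$ composed of primes $p\leq w$. The total weight is
\begin{equation*}
\prod_{p\leq w}\left(1+\frac{g_\nu(p)}{p}\right)\gg(\log w)^{M(\nu)}.
\end{equation*}
The weighted mean of $\log q$ is at most $\sum_{p\leq w}g_\nu(p)(\log p)/p\leq C\log w$ for some constant $C$. If $w=z^{1/(2C)}$, then Markov's inequality shows that the integers $q<z$ carry at least half of the weight.
\end{proof}

The second consequence is equidistribution along short progressions.

\begin{lem}\label{incomplete} Let $Q$ be a polynomial, let $b$, $d$, and $N\geq0$ be integers, and let $p\nmid 2dmn$. Then
\begin{equation*}
\sum_{\substack{1\leq j\leq N\\ p\nmid b+jd}}Q(K(b+jd;p))=N\int Q\,d\mu+O_Q\left(\frac{N}{\sqrt p}+\sqrt p\log p\right).
\end{equation*}
\end{lem}
\begin{proof}
Set $f(a)=Q(K(a;p))-\int Q\,d\mu$ if $p\nmid a$, and $f(a)=-\int Q\,d\mu$ if $p\mid a$. We expand $Q$ in the basis $U_k$. Theorem \ref{katz} shows that
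\begin{equation*}
\sum_{a\bmod p}f(a)e(ha/p)\ll_Q\sqrt p
\end{equation*}
for every $h$. By Fourier inversion
\begin{equation*}
\sum_{j=1}^Nf(b+jd)\ll_Q\frac{1}{\sqrt p}\sum_{h\bmod p}\Big\lvert\sum_{j=1}^Ne(hdj/p)\Big\rvert\ll\frac{N+p\log p}{\sqrt p}.\qedhere
\end{equation*}
\end{proof}

\section{Sieve estimates}
For $z\geq2$ and $q\geq 1$ let
\begin{equation*}
P(z)=\prod_{p<z}p,\qquad W_q(z)=\prod_{p<z,\ p\nmid q}\left(1-\frac1p\right).
\end{equation*}
Mertens' theorem gives
\begin{equation}\label{mertens}
\frac{W_q(z)}{q}\ll\frac{1}{\varphi(q)\log z},
\end{equation}
and the two sides have the same order of magnitude when $q<z$.

We use the following special case of the fundamental lemma of sieve theory \cite[Lemma 6.3]{IK}. There is an absolute constant $s_0\geq2$ such that, for every $z\geq2$, one can find real numbers $\lambda_d^{\pm}$ with $\abs{\lambda_d^\pm}\leq1$, supported on the divisors $d\leq z^{s_0}$ of $P(z)$, which satisfy
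\begin{equation}\label{sieve-weights}
\sum_{d\mid r}\lambda_d^-\leq 1_{(r,P(z))=1}\leq\sum_{d\mid r}\lambda_d^+
\end{equation}
for all $r\geq 1$, and
\begin{equation}\label{sieve-main}
\frac12W_q(z)\leq\sum_{(d,q)=1}\frac{\lambda_d^{\pm}}{d}\leq2W_q(z)
\end{equation}
for all $q\geq 1$. The constant $s_0$ is fixed from now on.

\begin{lem}\label{rough} Let $J\subset(0,\infty)$ be an interval of length $L$, let $(a,q)=1$, and let $z\geq 2$. Denote by $R$ the number of integers $r\in J$ with $r\equiv a\bmod q$ and $(r,P(z))=1$.
\begin{enumerate}[label=(\roman*)]
\item\label{rough-upper} We have $R\ll L/(\varphi(q)\log z)+z^{s_0}$.
\item\label{rough-lower} If $z$ is large, $q<z$, and $L\geq z^{s_0+2}$, then $R\gg L/(\varphi(q)\log z)$.
\end{enumerate}
The implied constants are absolute.
\end{lem}
\begin{proof}
An integer $r\equiv a\bmod q$ has only divisors prime to $q$. Therefore
\begin{equation*}
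\sum_{\substack{r\in J\\ r\equiv a\bmod q}}\ \sum_{d\mid r}\lambda_d^\pm=\frac Lq\sum_{(d,q)=1}\frac{\lambda_d^\pm}{d}+O(z^{s_0}).
\end{equation*}
Both claims follow from \eqref{mertens}, \eqref{sieve-weights}, and \eqref{sieve-main}. In \ref{rough-lower} the main term is $\gg z^{s_0+1}/\log z$, so it dominates the error.
\end{proof}

\section{Bounds for twisted multiplicative functions}
The upper bound in Theorem \ref{moments} uses very little about Kloosterman sums, and we prove it in a general setting. Let $F(a;c)\geq0$ be defined for $c\geq1$ and reduced classes $a$ modulo $c$. We say that $F$ is \emph{twisted multiplicative} if $F(1;1)=1$ and
\begin{equation*}
F(a;qr)=F(ar;q)F(aq;r),\qquad (q,r)=1.
\end{equation*}
In that case
\begin{equation*}
g(q)=\frac1{\varphi(q)}\,\sumstar_{a\bmod q}F(a;q)
\end{equation*}
is multiplicative. When $F$ does not depend on $a$, the next result is a case of Shiu's theorem \cite{Shiu}.

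\begin{prop}\label{shiu} Let $F$ be twisted multiplicative, and assume that $F(a;c)\leq B\tau(c)^B$ for some $B\geq1$. Then for $x\geq2$ and $x^\e\leq y\leq x$ we have
\begin{equation*}
\sum_{x<c\leq x+y}F(1;c)\ll_{B,\e}\frac{y}{\log x}\exp\Big(\sum_{p\leq x}\frac{g(p)}{p}\Big).
\end{equation*}
\end{prop}
\begin{proof}
We may assume that $x$ is large. Denote the exponential on the right by $E$, so that $E\geq1$, and set
\begin{equation*}
Z=y^{1/(2s_0)},\qquad A=8Bs_0/\e,\qquad p_0=e^{8(A+1)}.
\end{equation*}
Given $c\in(x,x+y]$, list the prime powers that exactly divide $c$ in increasing order of the primes. Let $q$ be the product of the longest initial segment whose product is at most $Z$, and write $c=qr$. Then $r>1$ and $(q,r)=1$. Let $p$ be the least prime factor of $r$, with $p^k\,\|\, r$. All prime factors of $q$ are less than $p$, and
\begin{equation}\label{maximal}
q\leq Z<qp^k.
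\end{equation}

We begin by discarding two sparse sets of moduli. Suppose first that $p\leq Z^{1/2}$ and $q\leq Z^{1/2}$. Then $p^k>Z^{1/2}$ by \eqref{maximal}. The least power of $p$ that exceeds $Z^{1/2}$ is thus a squarefull divisor of $c$ in $(Z^{1/2},Z]$. Since there are $O(t^{1/2})$ squarefull numbers up to $t$, and $Z\leq y$, there are $O(yZ^{-1/4})$ such $c$. Suppose next that $p<p_0$ and $q>Z^{1/2}$. There are at most $(\log x)^{O(1)}$ choices of $q$, so again there are $O(yZ^{-1/4})$ such $c$. The divisor bound gives $F(1;c)\ll Z^{1/8}$. Hence the two sets contribute $O(yZ^{-1/8})$, which is acceptable.

For each remaining $c$, let $s\geq1$ be the least integer with $p>Z^{1/(s+1)}$. The number of prime factors of $r$, counted with multiplicity, is at most
\begin{equation*}
\frac{(s+1)\log(2x)}{\log Z}\leq\frac{8s_0s}{\e}.
\end{equation*}
It follows that $F(q;r)\leq Be^{As}$, and so
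\begin{equation}\label{split}
F(1;c)=F(r;q)F(q;r)\leq Be^{As}F(r;q).
\end{equation}
If $s\geq2$, then $p\leq Z^{1/s}\leq Z^{1/2}$. As $c$ has not been discarded, this forces
\begin{equation}\label{large-s}
q>Z^{1/2},\qquad p_0\leq p\leq Z^{1/s}\qquad (s\geq2).
\end{equation}
In particular $z=Z^{1/(s+1)}$ satisfies $2\leq z\leq Z^{1/2}$ for every $s$ that occurs.

Now fix $s$, $q$, and the class of $r$ modulo $q$. The integer $r$ is prime to $P(z)$ and lies in an interval of length $y/q$. We have $z^{s_0}\leq y^{1/4}$ and $q\varphi(q)\leq y^{1/2}$, so Lemma \ref{rough}\ref{rough-upper} shows that the number of such $r$ is $O(sy/(q\varphi(q)\log x))$. We insert \eqref{split} and sum over the reduced classes modulo $q$. If $\mathcal Q_s$ is the set of all $q$ that occur together with $s$, then the moduli with this value of $s$ contribute
\begin{equation}\label{class-s}
\ll se^{As}\frac{y}{\log x}\sum_{q\in\mathcal Q_s}\frac{g(q)}{q}.
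\end{equation}

It remains to show that
\begin{equation}\label{rankin}
\sum_{q\in\mathcal Q_s}\frac{g(q)}{q}\ll e^{-(A+1)s}E,
\end{equation}
for then the sum of \eqref{class-s} over $s$ is $O(yE/\log x)$. We use the bound $g(\ell^j)\leq B(j+1)^B$. For $s=1$ we get \eqref{rankin} by majorizing the sum by its Euler product. For $s\geq2$ put $w=Z^{1/s}$ and $\sigma=2(A+1)/\log w$. By \eqref{large-s} we have $\sigma\leq1/4$ and
\begin{equation*}
\sum_{q\in\mathcal Q_s}\frac{g(q)}{q}\leq Z^{-\sigma/2}\prod_{\ell\leq w}\Big(1+\sum_{j\geq1}\frac{g(\ell^j)}{\ell^{j(1-\sigma)}}\Big)\ll e^{-(A+1)s}\exp\Big(\sum_{\ell\leq w}\frac{g(\ell)\ell^\sigma}{\ell}\Big).
\end{equation*}
Here $\ell^\sigma=1+O_A(\log\ell/\log w)$, and $\sum_{\ell\leq w}(\log \ell)/\ell\ll\log w$. So the last exponential is $O(E)$, which proves \eqref{rankin}.
\end{proof}

\section{Large Kloosterman sums in residue classes}
In the previous section the factor belonging to $r$ was bounded trivially. We now show that, for Kloosterman sums, this loses only a constant for a positive proportion of the relevant $r$. Throughout this section $x$ is large and
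\begin{equation}\label{parameters}
x^{3/5+\e}\leq y\leq x,\qquad z=x^\eta,\qquad\eta=\frac{\e}{4(s_0+3)}.
\end{equation}
Note that \eqref{parameters} implies $\e\leq2/5$. We take any $q<z$ and any $a$ prime to $q$, and abbreviate
\begin{equation*}
Y=\frac{y}{q\varphi(q)\log x}.
\end{equation*}
All estimates below are uniform in $q$ and $a$.

\begin{prop}\label{large-values} There is a constant $\beta_0>0$, depending only on $\e$, such that the conditions
\begin{equation*}
x<qr\leq x+y,\quad r\equiv a\bmod q,\quad (r,P(z))=1,\quad\abs{K(q;r)}\geq\beta_0
\end{equation*}
hold for $\gg Y$ integers $r$.
\end{prop}

Lemma \ref{incomplete} controls the Kloosterman sum at a prime $p\mid r$ only if the cofactor varies over more than $\sqrt p$ values. We therefore work with integers that have no very large prime factor. Let $\mathcal R$ be the set of squarefree $r$ with $x<qr\leq x+y$ and $r\equiv a\bmod q$, all of whose prime factors lie in $[z,2x^{2/5}]$.

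\begin{lem}\label{many} We have $\#\mathcal R\gg Y$.
\end{lem}
\begin{proof}
We consider $r=p_1p_2u$, where $p_1$ and $p_2$ are primes in $(x^{3/10},x^{3/10+\e/4}]$ and $(u,P(z))=1$. If $qr\leq x+y$, then $u\leq2x^{2/5}$, so every prime factor of $r$ lies in $[z,2x^{2/5}]$.

For fixed $p_1$ and $p_2$, the conditions $x<qr\leq x+y$ and $r\equiv a\bmod q$ confine $u$ to a reduced class modulo $q$ and to an interval of length
\begin{equation*}
\frac{y}{qp_1p_2}\geq\frac{x^{\e/2}}{z}\geq z^{s_0+2}.
\end{equation*}
By Lemma \ref{rough}\ref{rough-lower} there are $\gg Y/(p_1p_2)$ such $u$. The sum of $1/(p_1p_2)$ is $\gg1$. An integer $r\leq2x$ has at most three prime factors exceeding $x^{3/10}$, so it arises from at most nine pairs $(p_1,p_2)$. We thus obtain $\gg Y$ distinct integers $r$. The number of them that are not squarefree is
\begin{equation*}
\leq\sum_{z\leq p\leq2x^{2/5}}\left(\frac{y}{q^2p^2}+1\right)\ll\frac{y}{q^2z}+x^{2/5}=o(Y).\qedhere
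\end{equation*}
\end{proof}

\begin{lem}\label{few} For every $\rho>0$ there is a $\beta\in(0,1)$ with the following property. If $x$ is large in terms of $\rho$, then the number of $r\in\mathcal R$ having a prime factor $p$ with
\begin{equation}\label{small}
\abs{K(qr/p;p)}\leq\beta
\end{equation}
is $O(\rho Y)$. The implied constant depends only on $\e$.
\end{lem}
\begin{proof}
Let $Q(t)=2(1-t^2/4)^j$, with $j$ so large that $\int Q\,d\mu\leq\rho$. Then $Q\geq0$ on $[-2,2]$. We choose $\beta\in(0,1)$ such that $Q\geq1$ on $[-\beta,\beta]$.

Fix a prime $p\in[z,2x^{2/5}]$. As $x$ is large, $p\nmid2mnq$. If $r=pu\in\mathcal R$, then $u$ lies in a fixed interval $J$ of length $L=y/(qp)$, and
\begin{equation*}
pu\equiv a\bmod q,\qquad p\nmid u,\qquad(u,P(z))=1.
\end{equation*}
By \eqref{sieve-weights}, the number $N_p$ of $r\in\mathcal R$ that are divisible by $p$ and satisfy \eqref{small} obeys
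\begin{equation*}
N_p\leq\sum_{(d,q)=1}\lambda_d^+\sum_{\substack{u\in J,\ d\mid u,\ p\nmid u\\ pu\equiv a\bmod q}}Q(K(qu;p)).
\end{equation*}
Apart from the condition $p\nmid u$, the numbers $qu$ in the inner sum form an arithmetic progression with $L/(qd)+O(1)$ terms and difference $q^2d$. This difference is prime to $p$, because $d\mid P(z)$. Lemma \ref{incomplete} and \eqref{sieve-main} give
\begin{equation*}
N_p\leq\frac{2\rho LW_q(z)}{q}+O_\rho\left(\frac{L\log x}{q\sqrt z}+z^{s_0}\sqrt p\log x\right).
\end{equation*}
The main term is $O(\rho Y/p)$ by \eqref{mertens}. The ratio of the error term to $Y/p$ is
\begin{equation*}
\ll_\rho\left(z^{-1/2}+\frac{z^{s_0+2}p^{3/2}}{y}\right)(\log x)^2\ll\big(z^{-1/2}+x^{-3\e/4}\big)(\log x)^2,
\end{equation*}
where we have used $p^{3/2}\ll x^{3/5}$ and \eqref{parameters}. This tends to zero. Hence $N_p\ll\rho Y/p$ for large $x$, and the lemma follows from $\sum_{z\leq p\leq x}1/p\ll_\e1$.
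\end{proof}

\begin{proof}[Proof of Proposition \ref{large-values}]
By Lemmas \ref{many} and \ref{few} we can fix $\rho$ so small that at least half of the $r\in\mathcal R$ have no prime factor satisfying \eqref{small}. Such an $r$ is squarefree and has at most $2/\eta$ prime factors. By \eqref{twisted}
\begin{equation*}
\abs{K(q;r)}=\prod_{p\mid r}\abs{K(qr/p;p)}\geq\beta^{2/\eta}.
\end{equation*}
So we may take $\beta_0=\beta^{2/\eta}$.
\end{proof}

\section{Proof of the main theorems}
\subsection{The moments}
Theorem \ref{moments} is obtained by combining the last two sections with the mean values from Section \ref{sec-equi}.

\begin{proof}[Proof of Theorem \ref{moments}]
The function $F(a;c)=\abs{K(a;c)}^\nu$ satisfies the hypotheses of Proposition \ref{shiu}, by \eqref{weil} and \eqref{twisted}. Its average is $g_\nu$, so Lemma \ref{mean-values} gives \ref{upper}.

For \ref{lower} let $z$ be as in \eqref{parameters}. We keep only the moduli $c=qr$ with $q<z$ and $(r,P(z))=1$. Such a factorization of $c$ is unique, and $K(1;c)=K(r;q)K(q;r)$. We sort the integers $r$ by their class modulo $q$ and apply Proposition \ref{large-values}. This gives
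\begin{align*}
\sum_{x<c\leq x+y}\abs{K(1;c)}^\nu&\gg\sum_{q<z}\ \sumstar_{a\bmod q}\abs{K(a;q)}^\nu\frac{y}{q\varphi(q)\log x}\\
&=\frac{y}{\log x}\sum_{q<z}\frac{g_\nu(q)}{q}.
\end{align*}
By Lemma \ref{mean-values} the right-hand side is $\gg y(\log x)^{M(\nu)-1}$.
\end{proof}

\subsection{The Kuznetsov formula}
The smoothed form of \eqref{LS} is treated by Kuznetsov's method. Since we cannot afford to lose even a logarithm, we give the details, for both signs of $mn$. As $S(-m,-n;c)=S(m,n;c)$, we may assume that $m>0$.

Let
\begin{equation*}
u_j(z)=\sqrt{\Im z}\,\sum_{l\neq0}\rho_j(l)K_{it_j}(2\pi\abs l\Im z)\,e(l\Re z)
\end{equation*}
run over an orthonormal basis of Maa{\ss} cusp forms for $\mathrm{SL}_2(\mathbb Z)$, each even or odd, with eigenvalues $1/4+t_j^2$. For this group $t_j>1$. Put $\tau_t(l)=\sum_{ab=\abs l}(a/b)^{it}$. For even $k\geq 12$ and $n>0$ let
\begin{equation*}
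\Delta_k=\frac{\Gamma(k-1)}{(4\pi\sqrt{mn})^{k-1}}\sum_f\overline{a_f(m)}a_f(n),
\end{equation*}
where $f(z)=\sum a_f(l)e(lz)$ runs over an orthonormal basis of the holomorphic cusp forms of weight $k$. For $n<0$ we set $\Delta_k=0$. Finally, let $\mathcal J_s$ be the Bessel function $J_s$ if $n>0$, and $I_s$ if $n<0$.

For $\phi\in C_c^\infty(0,\infty)$ define
\begin{equation}\label{transform}
\widehat\phi(t)=\frac{\pi i}{2\sinh\pi t}\int_0^\infty\big(\mathcal J_{2it}(u)-\mathcal J_{-2it}(u)\big)\phi(u)\frac{du}{u}.
\end{equation}
With $\alpha=4\pi\sqrt{\abs{mn}}$, the Kuznetsov formula \cite{Kuznetsov}, \cite[Thms.~2.3 and 2.5]{Motohashi} states that
\begin{align}\label{trace}
\sum_{c\geq1}\frac{S(m,n;c)}{c}\phi\Big(\frac\alpha c\Big)={}&\sum_j\frac{\overline{\rho_j(m)}\rho_j(n)}{\cosh\pi t_j}\widehat\phi(t_j)+\frac1\pi\int_{\mathbb R}\frac{\tau_t(m)\tau_t(n)}{\abs{\zeta(1+2it)}^2}\widehat\phi(t)\,dt\\
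\nonumber&+\sum_{\substack{k\geq12\\ k\text{ even}}}\frac{i^k(k-1)}{\pi}\Delta_k\int_0^\infty J_{k-1}(u)\phi(u)\frac{du}{u}.
\end{align}
For fixed $l\neq 0$ and $U\geq1$ we have
\begin{equation}\label{spectral-bounds}
\sum_{t_j\leq U}\frac{\abs{\rho_j(l)}^2}{\cosh\pi t_j}\ll_l U^2,\qquad\frac{1}{\zeta(1+2it)}\ll\log(2+\abs t),\qquad\Delta_k\ll1.
\end{equation}
The first bound is contained in \cite[Thm.~6]{Kuznetsov}, and the second is classical. The third follows from Petersson's formula and the inequality
\begin{equation}\label{bessel}
\abs{J_{k-1}(u)}\leq\frac{(u/2)^{k-1}}{(k-1)!},\qquad u>0.
\end{equation}

Let $2\leq T\leq x$. We choose a smooth function $V$ with values in $[0,1]$, equal to $1$ on $[1,x]$ and supported in $[1/2,x+x/T]$, such that
\begin{equation}\label{derivatives}
\int_0^\infty\abs{V'(v)}dv\ll1,\qquad\int_0^\infty\abs{(vV'(v))'}dv\ll T.
\end{equation}
Our test function is $\phi(u)=V(\alpha/u)$.

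\begin{lem}\label{transform-bounds} We have $\widehat\phi(t)\ll(\log x)^2$ for $\abs t\leq1$, and
\begin{equation*}
\widehat\phi(t)\ll\abs t^{-3/2}\min(1,T/\abs t),\qquad\abs t\geq1.
\end{equation*}
\end{lem}
\begin{proof}
Consider the Mellin transform
\begin{equation*}
\Phi(s)=\int_0^\infty\phi(u)\Big(\frac u2\Big)^s\frac{du}{u}=\int_0^\infty V(v)\Big(\frac{\alpha}{2v}\Big)^s\frac{dv}{v},\qquad\Re s\geq0.
\end{equation*}
On the support of $V$ we have $\alpha/(4x)\leq\alpha/(2v)\leq\alpha$. So both $\Phi(s)$ and $\Phi'(s)$ are $O(\alpha^{\Re s}(\log x)^2)$. Integrating by parts once or twice and using \eqref{derivatives}, we also find
\begin{equation}\label{mellin}
\Phi(s)\ll\alpha^{\Re s}\min\big(\abs s^{-1},T\abs s^{-2}\big).
\end{equation}
The power series of the Bessel function gives
\begin{equation*}
H(t):=\int_0^\infty\mathcal J_{2it}(u)\phi(u)\frac{du}{u}=\sum_{l\geq0}\frac{(-\operatorname{sgn}n)^l\,\Phi(2l+2it)}{l!\,\Gamma(l+1+2it)}.
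\end{equation*}

For $\abs t\leq1$ the functions $1/\Gamma(l+1+2it)$ and their derivatives are bounded uniformly in $l$. Hence $H'(t)\ll(\log x)^2$ and $H(t)-H(-t)\ll\abs t(\log x)^2$. In view of \eqref{transform}, this proves the first claim.

For $\abs t\geq1$ we have
\begin{equation*}
\abs{\Gamma(l+1+2it)}\geq\abs{\Gamma(1+2it)}\gg\abs t^{1/2}e^{-\pi\abs t}.
\end{equation*}
Together with \eqref{mellin} this gives $H(t)\ll e^{\pi\abs t}\abs t^{-3/2}\min(1,T/\abs t)$, and the second claim follows.
\end{proof}

\subsection{Applying the Kuznetsov formula}
We can now complete the argument.

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $x$ is large. As $\phi$ is supported in $(0,2\alpha]$, the bounds \eqref{spectral-bounds} and \eqref{bessel} show that the holomorphic term in \eqref{trace} is $O(1)$. In the other two terms, the range $\abs t\leq1$ contributes $O((\log x)^2)$. By the Cauchy--Schwarz inequality, \eqref{spectral-bounds}, and Lemma \ref{transform-bounds}, a range $U<\abs t\leq2U$ with $U\geq1$ contributes $O(U^{1/2}\min(1,T/U))$. Summing over $U=1,2,4,\ldots$ we obtain
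\begin{equation*}
\sum_{c\geq1}\frac{S(m,n;c)}{c}V(c)\ll T^{1/2}+(\log x)^2.
\end{equation*}

Assume that $T\leq x^{1/2}$. The last sum differs from \eqref{LS} by at most
\begin{equation*}
x^{-1/2}\sum_{x<c\leq x+x/T}\frac{\abs{S(m,n;c)}}{\sqrt c}\ll\frac{x^{1/2}}{T(\log x)^{3\kappa}}.
\end{equation*}
Here we have used Theorem \ref{moments}\ref{upper} with $\nu=1$ and $\e=1/2$, and the identity $1-M(1)=3\kappa$. Therefore
\begin{equation*}
\sum_{c\leq x}\frac{S(m,n;c)}{c}\ll T^{1/2}+\frac{x^{1/2}}{T(\log x)^{3\kappa}}+(\log x)^2.
\end{equation*}
For $T=x^{1/3}(\log x)^{-2\kappa}$ the first two terms both equal $x^{1/6}(\log x)^{-\kappa}$, and the theorem follows.
\end{proof}

\end{document}
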